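# A dimension-free Gaussian coupling, multivariate KMT rates, and uniform inference for M-estimators under minimal conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** A sum of independent centred vectors in the unit ball of $\mathbb R^K$ can be coupled with a Gaussian vector of the same covariance so that the error is $O(\log K)$ in the maximum norm. The bound is sharp, and it does not depend on the number of summands or on the covariance. We deduce the Komlós–Major–Tusnády (KMT) rate $n^{-1/2}$, up to logarithms, for the empirical distribution function in every dimension. We also obtain the optimal strong approximation exponent for VC-type classes under every distribution. For spline and other partitioning-based M-estimators with bounded scores, we prove optimal uniform rates when $K\log n/n\to0$. Uniform confidence bands are valid under the same condition up to logarithms.

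## 1. Background and results

Throughout, $|\cdot|$ is the Euclidean norm, $|\cdot|_\infty$ is the maximum norm, $\|V\|_p=(E|V|^p)^{1/p}$, and $A:B=\sum_{j,k}A_{jk}B_{jk}$. Probability spaces are enlarged when needed.

Cattaneo, Feng and Shigida [CFS] study M-estimators built from $K$ locally supported basis functions. Up to logarithms, they need $K^2/n\to0$ for uniform consistency and $K^3/n\to0$ for Gaussian approximation. The natural condition is $K/n\to0$. They state the consistency gap as an open question. The Gaussian approximation gap comes from Yurinskii's coupling, which limits much of nonparametric uniform inference in the same way. We close both gaps.

### 1.1 The coupling

Let $S$ be a sum of $n$ independent centred vectors in the unit ball of $\mathbb R^K$, and let $Z\sim N(0,\operatorname{Cov}S)$. The known general bounds on $|S-Z|_\infty$ are polynomial in $n$ or in $K$.

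- Yurinskii's method [Y, BCCF] gives $n^{1/3}$ times logarithms. Its higher-order form gives $n^{1/4}$ when third moments vanish. See the recent paper and survey [CMU].
- Zaitsev's inequality [Za] gives a power of $K$. Wasserstein bounds [Zh, EMZ, B, FK1] give $\sqrt K$ at best.

**Theorem 1.** *There is a universal constant $C$ with the following property. Let $X_1,\dots,X_n$ be independent centred random vectors in $\mathbb R^K$ with $|X_i|\le b$, and let $S=\sum_iX_i$. For every $p\ge2$ there is a coupling of $S$ and $Z\sim N(0,\operatorname{Cov}S)$ such that*
$$\|\langle u,S-Z\rangle\|_p\le C\,b\,p\,|u|\qquad\text{for all }u\in\mathbb R^K.\tag{1}$$
*In particular, for any $u_1,\dots,u_M$ in the unit ball and any $t\ge2$, there is a coupling with*
$$P\Big(\max_{j\le M}|\langle u_j,S-Z\rangle|>eCb\,(t+\log M)\Big)\le e^{-t}.\tag{2}$$

Inequality (2) follows from (1) with $p=t+\log M$, Markov's inequality and a union bound.

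The order $\log K$ for $|S-Z|_\infty$ is sharp. Let each coordinate of $S$ be a sum of $m=\lfloor\frac14\log K\rfloor$ independent signs, so that each summand is some $\pm e_j$. Then $|S|_\infty\le m$, whereas $|Z|_\infty\ge2m$ with probability tending to one.

Directional bounds of the form (1) were obtained for log-concave summands by Fang and Koike [FK2]. The recent preprint [W] bounds quadratic functionals of the coupling error, and we claim no novelty for $p=2$. Coordinatewise second moments yield only $\sqrt K$ in the maximum norm. All our applications need $p$ to grow logarithmically.

### 1.2 Empirical processes

Let $x_1,x_2,\dots$ be i.i.d. with law $P$. Put $\mathbb G_nf=n^{-1/2}\sum_{i\le n}(f(x_i)-Pf)$, and let $\mathbb G_P$ be the $P$-Brownian bridge.

A pointwise measurable class $\mathcal F$ is of *VC type $(A,v)$* if $|f|\le1$ on $\mathcal F$ and its $L^2(Q)$ covering numbers are at most $(A/\epsilon)^v$ for all probability measures $Q$ and all $\epsilon\le1$.

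**Theorem 2.** *Fix $a>0$. For every $P$ and $n\ge2$ there is a coupling such that $\sup_{\mathcal F}|\mathbb G_n-\mathbb G_P|\le C\delta_n$ with probability at least $1-n^{-a}$, in each of the following cases. The constant $C$ does not depend on $P$ or $n$.*

**(a)** *$\mathcal F=\{1_{(-\infty,t]}:t\in\mathbb R^d\}$, with $\delta_n=n^{-1/2}\log^{d+1}n$. Moreover, there is a single sequence of independent bridges $B_i$ such that*
$$\sup_{\mathcal F}\Big|\sqrt n\,\mathbb G_n-\sum_{i\le n}B_i\Big|=O(\log^{d+2}n)\quad\text{almost surely.}$$

**(b)** *$\mathcal F$ is of VC type $(A,v)$, with*
$$\delta_n=n^{-1/v}(\log n)^{1/2+1/v}\ \text{ if }v>2,\qquad \delta_n=n^{-1/2}\log^{5/2}n\ \text{ if }v\le2.$$
*For every $v\ge2$ the exponent $1/v$ cannot be improved.*

**(c)** *$\mathcal F=\{k((\cdot-y)/h):y\in\mathbb R^d\}$, with $\delta_n=n^{-1/2}\log n$ and $C$ independent of $h$. Here $k$ is the Fourier transform of a finite complex measure, and its translates form a class of VC type.*

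The previous results known to us are as follows.

- **Distribution functions.** The rate $n^{-1/2}$, up to logarithms, was known for $d=1$ [KMT] and for the uniform law in $d=2$ [T]. For $d\ge3$ the best exponent was $n^{-1/6}$ [DMR]; see also [Ma].
- **VC-type classes.** Up to logarithms, the general Gaussian rates were $n^{-1/(2+5v)}$ [BM] and $n^{-1/(6+2v)}$ [CMU]. Applying Wasserstein bounds to a net gives $n^{-1/(2+2v)}$. Faster rates needed geometric conditions on $P$ and $\mathcal F$ [Ma, R, CY].
- **Kernels.** Part (c) gives the normalized kernel density process the rate $\log n/\sqrt{nh^d}$ in every dimension. Cattaneo and Yu [CY] obtained this for $d\le2$, and $(nh^d)^{-1/d}$ up to logarithms for $d\ge3$.

These applications factor the function class through a Hilbert space. The next theorem shows that this loses only logarithms in the worst case. Let $A$ be a matrix with $M$ rows.

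- Let $\gamma_2(A)$ be the least $\gamma$ such that $A=UV$, where the rows of $U$ have norm at most $\gamma$ and the columns of $V$ have norm at most $1$.
- Let $\Delta(A)$ be the infimum of those $\delta$ for which every sum $S$ of independent centred vectors, with values among the columns of $\pm A$, has a coupling with $P(|S-Z|_\infty>\delta)\le\frac12$.

**Theorem 3.** *For universal constants $c,C>0$,*
$$c\,\gamma_2(A)/\log 2M\le\Delta(A)\le C\,\gamma_2(A)\log 2M.$$

By [MNT], the worst-case strong approximation error therefore equals hereditary discrepancy up to logarithmic factors.

### 1.3 M-estimators

Theorem 4 in Section 4 gives the precise statements. The table compares the side conditions for quantile, distribution and logistic regression with splines. Here $m$ is the smoothness and $d$ is the number of covariates.

| Result | [CFS], up to logarithms | This paper |
|---|---|---|
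| Uniform rate and Bahadur representation | $K^2/n\to0$ and $m>d/2$ | $K\log n/n\to0$ |
| Undersmoothed uniform confidence bands | $K^3/n\to0$, which forces $m>d$ | $K\log^5n/n\to0$ |

Two limitations should be noted. The coupling in Theorem 1 depends on $p$. The logarithmic exponents in Theorem 2 are not claimed to be optimal, and in part (a) the classical results for $d\le2$ are better by one logarithm.

## 2. Proof of Theorem 1

We smooth $S$ and follow the Ornstein–Uhlenbeck flow, using an exchangeable pair as in [B, FK1]; see also [LNP]. Two further devices remove the dependence on the covariance spectrum.

1. Taylor's formula is applied along a curved path that moves first in the directions of large variance.
2. The forward–backward martingale decomposition of Lyons and Zheng [LZ] makes errors from different times add in square.

### 2.1 A transport lemma

Let $\varphi$ be the standard Gaussian density and $\mathcal Lf=\Delta f-\langle x,\nabla f\rangle$. Call $h_t(x)$ *regular* if it is smooth on $[0,\infty)\times\mathbb R^K$ and if $h_t/\varphi$ and all its $x$-derivatives decay faster than every power of $|x|$, locally uniformly in $t$.

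**Lemma 1.** *Let $\rho_t$ be positive probability densities with $\partial_t\rho_t=\mathcal L^*\rho_t$. Let $m_t$ be matrix-valued, not necessarily symmetric. Suppose both are regular and*
$$-\int(\mathcal Lf)\,\rho_t\,dx=\int m_t:\nabla^2f\,dx\qquad(f\in C_c^\infty).\tag{3}$$
*Then there is a coupling of $W\sim\rho_0$ and $G\sim\varphi$ such that, for all $u$ and all $p\ge2$,*
$$\|\langle u,W-G\rangle\|_p^2\le Cp\int_0^\infty e^{-2t}\,\big\|m_t^\top u/\rho_t\big\|_{L^p(\rho_t)}^2\,dt.$$

*Proof.* Fix $T>0$ and $\epsilon\in(0,1)$. Put
$$\varrho_t=(1-\epsilon)\rho_t+\epsilon\varphi,\qquad \tilde m_t=\frac{(1-\epsilon)m_t}{\varrho_t},\qquad V_{t,j}=\frac1{\varrho_t}\sum_k\partial_k(\varrho_t\tilde m_{t,jk}).$$
Since $\varrho_t/\varphi\ge\epsilon$, the fields $\tilde m_t$, $V_t$ and $\nabla\log(\varrho_t/\varphi)$ are bounded, with bounded $x$-derivatives, for $t\le T$.

By (3) and $\mathcal L^*\varphi=0$, we have $\partial_t\varrho_t=\mathcal L^*\varrho_t=-\operatorname{div}(\varrho_tV_t)$. Hence
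$$\partial_s\varrho_{T-s}=\mathcal L^*\varrho_{T-s}+2\operatorname{div}(\varrho_{T-s}V_{T-s}).$$
This is the Fokker–Planck equation of
$$dY_s=\beta_s(Y_s)\,ds+\sqrt2\,dB_s,\qquad \beta_s(x)=-x-2V_{T-s}(x).$$
The drift is Lipschitz, so probability solutions are unique. Starting from $Y_0\sim\varrho_T$, we therefore have $Y_s\sim\varrho_{T-s}$.

Let $dG_s=-G_s\,ds+\sqrt2\,dB_s$ with the same $B$ and an independent $G_0\sim\varphi$. Then $G_T\sim\varphi$. Put $F_s=e^{s-T}\tilde m_{T-s}^\top u$. Solving the linear equation for $Y-G$ gives
$$\langle u,Y_T-G_T\rangle=e^{-T}\langle u,Y_0-G_0\rangle-2I,$$
where
$$I=\int_0^T\big(\operatorname{div}F_s+\langle F_s,\nabla\log\varrho_{T-s}\rangle\big)(Y_s)\,ds.$$

We now use the time-reversal theorem for diffusions with Lipschitz coefficients and smooth positive densities [HP]. It states that $\hat Y_t=Y_{T-t}$ satisfies
$$d\hat Y_t=(-\beta_{T-t}+2\nabla\log\varrho_t)(\hat Y_t)\,dt+\sqrt2\,d\hat B_t,$$
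where $\hat B$ is a Brownian motion in the filtration of $\hat Y$.

The Stratonovich integrals $\int_0^T F_s(Y_s)\circ dY_s$ and $\int_0^T F_{T-t}(\hat Y_t)\circ d\hat Y_t$ sum to zero, because their symmetric Riemann sums do. When both are converted to Itô form, the terms containing $\beta$ cancel and we obtain
$$-2I=\sqrt2\int_0^T\langle F_s(Y_s),dB_s\rangle+\sqrt2\int_0^T\langle F_{T-t}(\hat Y_t),d\hat B_t\rangle.$$
Both Itô integrals have quadratic variation $\int_0^T|F_s(Y_s)|^2ds$. For continuous martingales, the Burkholder–Davis–Gundy inequality holds with constant $C\sqrt p$. Together with Minkowski's inequality, this gives
$$\|I\|_p^2\le Cp\int_0^Te^{-2t}\|\tilde m_t^\top u\|_{L^p(\varrho_t)}^2\,dt.$$
Since $\varrho_t\ge(1-\epsilon)\rho_t$, we have $\|\tilde m_t^\top u\|_{L^p(\varrho_t)}\le\|m_t^\top u/\rho_t\|_{L^p(\rho_t)}$.

The law of $(Y_T,G_T)$ does not depend on $u$ or $p$, and $\|Y_0-G_0\|_p$ is bounded uniformly in $T$ and $\epsilon$. Let $T\to\infty$ and $\epsilon\to0$ along a weakly convergent subsequence, and apply Fatou's lemma. ∎

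### 2.2 A Stein identity along curved paths

Take $b=1$. Restricting to the range of $\Sigma=\operatorname{Cov}S$, we may assume that $\Sigma$ is invertible. For $t\ge0$ define
$$\Lambda=\Sigma+pI,\qquad r=e^{-t},\qquad\tau=1-r^2,\qquad\Gamma=\Lambda-r^2\Sigma=pI+\tau\Sigma.$$
Let $W_t=rS+\Gamma^{1/2}\xi$, where $\xi$ is an independent standard Gaussian vector. The densities $\rho_t$ of $\Lambda^{-1/2}W_t$ solve $\partial_t\rho_t=\mathcal L^*\rho_t$.

Let $X_i'$ be independent copies of the $X_i$, and put $D_i=X_i'-X_i$. The $D_i$ are independent and symmetric, with
$$|D_i|\le2,\qquad \sum_iED_iD_i^\top=2\Sigma.$$

Put $R_s=e^{-s\Lambda}$. The path $z_i(s)=r(I-R_s)D_i$ runs from $0$ to $rD_i$ as $s$ runs over $[0,\infty)$. Differentiating $f(x+z_i(s))+r\langle R_sD_i,\nabla f(x+z_i(s))\rangle$ in $s$ gives
$$f(x+rD_i)-f(x)-r\langle D_i,\nabla f(x)\rangle=r^2\int_0^\infty(R_sD_i)(\Lambda R_sD_i)^\top:\nabla^2f(x+z_i(s))\,ds.$$

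Set $x=W_t$, take expectations and sum over $i$. We use four facts.

- $W_t+rD_i$ has the same law as $W_t$.
- $\sum_iE[D_i\mid X_1,\dots,X_n,\xi]=-S$.
- Gaussian integration by parts gives $E\langle\Gamma^{1/2}\xi,\nabla f(W_t)\rangle=E[\Gamma:\nabla^2f(W_t)]$.
- Under the expectation in $\xi$, shifting $W_t$ by $z$ is the same as multiplying by $L(\Gamma^{-1/2}z)$, where $L(y)=\exp(\langle y,\xi\rangle-|y|^2/2)$.

With $y_i(s)=\Gamma^{-1/2}z_i(s)$, the result is
$$E\big[\langle W_t,\nabla f(W_t)\rangle-\Lambda:\nabla^2f(W_t)\big]=r^2E\big[N_t:\nabla^2f(W_t)\big],$$
$$N_t=\sum_i\int_0^\infty(R_sD_i)(\Lambda R_sD_i)^\top L(y_i(s))\,ds-\Sigma .$$
Thus (3) holds with
$$m_t(x)=r^2\rho_t(x)\,E\big[\Lambda^{-1/2}N_t\Lambda^{-1/2}\mid\Lambda^{-1/2}W_t=x\big].$$

Both $\rho_t$ and $m_t$ are mixtures of Gaussian densities with covariance $I-r^2\Lambda^{-1}\Sigma$, which lies strictly between $0$ and $I$. The centres are bounded, the weights have finite total mass, and the dependence on $t$ is smooth. Hence $\rho_t$ and $m_t$ are regular.

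Apply Lemma 1 with the vectors $\Lambda^{1/2}u$, then use Jensen's inequality and $d\tau=2e^{-2t}dt$. We obtain one coupling of $W_0$ with $Z'\sim N(0,\Lambda)$ such that, for all $u$,
$$\|\langle u,W_0-Z'\rangle\|_p^2\le Cp\int_0^1\|J_\tau\|_p^2\,d\tau,\qquad J_\tau=\Lambda^{-1/2}N_t^\top u.\tag{4}$$

### 2.3 Estimating $J_\tau$

Let $|u|=1$, and put
$$a_i(s)=\langle R_su,D_i\rangle,\qquad w_i(s)=\Lambda^{1/2}R_sD_i,\qquad A_i=\int_0^\infty a_i(s)^2ds.$$
We use $\Lambda\succeq pI$, the identity $\int_0^\infty2\Lambda R_s^2\,ds=I$, and $\sup_{\lambda>0}2\lambda^2e^{-2s\lambda}\le s^{-2}$. They give
$$\int_0^\infty|w_i|^2ds\le2,\qquad A_i\le\frac2p,\qquad\sum_iEA_i\le1,\qquad\sum_iE\,w_i(s)w_i(s)^\top\preceq s^{-2}I.\tag{5}$$
Also $\Gamma\succeq pI$, $\Gamma\succeq\tau\Lambda$, and $(1-e^{-x})^2\le\min(1,x)$. Hence
$$|y_i(s)|^2\le4\min(1/p,\ s/\tau).\tag{6}$$

Write $E_D$ for expectation over the $D_i$ with $\xi$ fixed, and put $U_i=\int_0^\infty a_iw_iL(y_i)\,ds$. Since
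$$\sum_iE\int_0^\infty(R_sD_i)(\Lambda R_sD_i)^\top ds=\Sigma,$$
we can write $J_\tau=J'+J''$, where
$$J'=\sum_i(U_i-E_DU_i),\qquad J''=\int_0^\infty\sum_iE_D\big[a_iw_i\,(L(y_i)-1)\big]ds .$$

**The term $J'$.** By (6), $\|L(y_i)\|_{L^p(\xi)}=e^{(p-1)|y_i|^2/2}\le e^2$. By (5) and Cauchy–Schwarz, $\|U_i\|_{L^p(\xi)}^2\le2e^4A_i$.

Given $\xi$, the $U_i$ are independent. Symmetrization and the Khintchine–Kahane inequality, followed by Minkowski's inequality in $\xi$, give
$$\|J'\|_p^2\le Cp\,\Big\|\sum_i|U_i|^2\Big\|_{p/2}\le Cp\,\Big\|\sum_iA_i\Big\|_{p/2}.$$
Since $0\le pA_i/2\le1$,
$$E\Big(\sum_iA_i\Big)^{p/2}\le E\exp\Big(\frac p2\sum_iA_i\Big)\le\exp\Big((e-1)\frac p2\sum_iEA_i\Big)\le e^p.$$
Therefore $\|J'\|_p^2\le Cp$.

**The term $J''$.** The product $a_iw_i$ is even in $D_i$, and $y_i$ is odd. By symmetry we may replace $L(y)$ by $\bar L(y)=e^{-|y|^2/2}\cosh\langle y,\xi\rangle$.

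With $g=\langle y,\xi\rangle$ we have $|\bar L(y)-1|\le g^2e^{|g|}+|y|^2$. Cauchy–Schwarz then gives $\|\bar L(y)-1\|_p\le Cp|y|^2$ whenever $|y|^2\le4/p$.

The last bound in (5) and Cauchy–Schwarz give, for each $\xi$,
$$\Big|\sum_iE_D\big[a_iw_i(\bar L(y_i)-1)\big]\Big|\le\frac1s\Big(\sum_iE_D\big[a_i^2(\bar L(y_i)-1)^2\big]\Big)^{1/2}.$$
Put $\eta(s)^2=\sum_iEa_i(s)^2$, so that $\int_0^\infty\eta^2\le1$. Minkowski's inequality and (6) yield
$$\|J''\|_p\le C\int_0^\infty\frac{\eta(s)}{\max(s,\tau/p)}\,ds .$$
The kernel $1/\max(s,x)$ defines the sum of the Hardy operator and its adjoint, so it has norm at most $4$ on $L^2(0,\infty)$. Substituting $x=\tau/p$ gives $\int_0^1\|J''\|_p^2\,d\tau\le Cp$.

**Conclusion.** By (4), $\|\langle u,W_0-Z'\rangle\|_p\le Cp$. By the gluing lemma, we may realize $W_0=S+\sqrt p\,\xi$ and $Z'=Z+\sqrt p\,\xi'$ on one space, with $Z\sim N(0,\Sigma)$ and $\xi'$ standard Gaussian. Since $\|\sqrt p\,\langle u,\xi\rangle\|_p\le p$, and likewise for $\xi'$, the triangle inequality proves (1). ∎

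## 3. Proofs of Theorems 2 and 3

We use one standard maximal inequality. Suppose $\mathcal H$ is of VC type $(A,v)$ with $A\le n^a$, and $\sup_{\mathcal H}Ph^2\le\sigma^2$. Then, with probability at least $1-n^{-a}$,
$$\max_{k\le n}\sup_{h\in\mathcal H}\Big|\sum_{i\le k}(h(x_i)-Ph)\Big|\le C_{v,a}\big(\sigma\sqrt{n\log n}+\log n\big).\tag{7}$$
This is [CCK, Corollary 5.1] combined with Talagrand's inequality [GN] and a union bound over $k$. The same bound holds for partial sums of independent Brownian bridges, by the inequalities of Dudley and Borell.

**Lemma 2.** *Let $\mathcal F$ be of VC type with $A\le n^a$, and let $\mathcal F_0\subset\mathcal F$ be an $n^{-1}$-net in $L^2(P)$ of polynomial size. Let $\chi$ be a measurable map into the unit ball of a separable Hilbert space. Suppose that each $f\in\mathcal F_0$ has an approximation $\tilde f=\langle u_f,\chi\rangle$ with*
$$|u_f|\le\gamma,\qquad|\tilde f|\le1,\qquad P(f-\tilde f)^2\le\epsilon^2.$$
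*Then there is a coupling such that, with probability at least $1-n^{-a}$,*
$$\sup_{\mathcal F}|\mathbb G_n-\mathbb G_P|\le C\Big((1+\gamma)\frac{\log n}{\sqrt n}+\epsilon\sqrt{\log n}\Big).$$

*Proof.* Project $\chi$ onto the span of the $u_f$, and apply (2) to $X_i=\chi(x_i)-P\chi$ with $t\asymp\log n$. This couples $(\mathbb G_n\tilde f)_{f\in\mathcal F_0}$ with $(\mathbb G_P\tilde f)_{f\in\mathcal F_0}$ to within $C\gamma\log n/\sqrt n$. By the gluing lemma, the Gaussian vector extends to a bridge that is also indexed by $\mathcal F$.

Bernstein's inequality, the Gaussian tail bound and a union bound control both processes on the polynomially many functions $f-\tilde f$. Inequality (7) with $\sigma=n^{-1}$ controls the passage from $\mathcal F_0$ to $\mathcal F$. ∎

We also use the usual dyadic factorization of thresholds. Any $M$ thresholds cut the line into at most $M+1$ intervals. Make these the leaves of a binary tree with $L=O(\log 2M)$ levels. Each point lies in at most $L$ nodes, and each of the $M$ half-lines is a disjoint union of at most $L$ nodes. After rescaling, we have for each threshold $t$
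$$1\{x\le t\}=\langle u_t,\chi(x)\rangle,\qquad|\chi|\le1,\qquad|u_t|\le L.\tag{8}$$

**Proof of Theorem 2(a).** The orthants in $\mathcal F_0$ involve polynomially many thresholds in each coordinate. The tensor product of $d$ copies of (8) satisfies Lemma 2 with $\gamma=O(\log^dn)$ and $\epsilon=0$.

For the sequential statement, use (8) once more to write $1\{i\le k\}=\langle u'_k,\chi'(i)\rangle$ for $i,k\le n$. Repeat the proof of Lemma 2 with summands $(\chi(x_i)-P\chi)\otimes\chi'(i)$ and directions $u_f\otimes u_k'$. This couples all partial sums up to $n$ with error $C\log^{d+2}n$, outside an event of probability $n^{-a}$. Apply this independently on consecutive blocks of lengths $2^{2^j}$, and use the Borel–Cantelli lemma. The block errors grow geometrically, so their sum is $O(\log^{d+2}n)$. ∎

**Proof of Theorem 2(b).** We may assume $v\ge2$.

*Step 1: a factorization on half of the space.* Fix a probability measure $Q$ and $\delta\le1$, and let $J=\lceil\log_2(1/\delta)\rceil$. For $0\le j\le J$, choose a $2^{-j}$-net $\mathcal N_j\subset\mathcal F$ in $L^2(Q)$ of size at most $C2^{jv}$.

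Let $\mathcal D_0=\mathcal N_0$. For $j\ge1$, let $\mathcal D_j$ consist of the differences between each element of $\mathcal N_j$ and a nearest element of $\mathcal N_{j-1}$. Then $Qg^2\le4^{1-j}$ on $\mathcal D_j$. Every $f\in\mathcal F$ is within $\delta$ of some $\pi f\in\mathcal N_J$, and $\pi f=\sum_{j\le J}g_j$ with $g_j\in\mathcal D_j$.

Put $\omega_j=2^{j(v/2-1)}$ and $\Omega=\sum_{j\le J}\omega_j$. The feature vector $\chi^0=(\omega_j^{-1/2}g)_{j\le J,\,g\in\mathcal D_j}$ satisfies $Q|\chi^0|^2\le C\Omega$. Moreover $\pi f=\langle u^0_f,\chi^0\rangle$ with $|u_f^0|^2=\Omega$.

By Markov's inequality and rescaling, there is a set $E$ with $Q(E)\ge\frac12$ on which
$$\pi f=\langle u_f,\chi\rangle,\qquad|\chi|\le1,\qquad|u_f|\le C\Omega.$$
Here $\Omega\le C\delta^{1-v/2}$ if $v>2$, and $\Omega\le C\log(2/\delta)$ if $v=2$.

*Step 2: exhaustion.* Let $\epsilon=(\log n/n)^{1/v}$, and let $O_0$ be the whole space. While $P(O_l)>\epsilon^2$, apply Step 1 with $Q=P(\cdot\mid O_l)$ and $\delta_l=2^{l/4}\epsilon$. This gives $E_l\subset O_l$ and a map $\pi_l$. Set $O_{l+1}=O_l\setminus E_l$. Then $P(O_l)\le2^{-l}$, so there are $O(\log n)$ steps and each $\delta_l\le1$.

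The function $\tilde f=\sum_l1_{E_l}\pi_lf$ satisfies $|\tilde f|\le1$ and
$$P(f-\tilde f)^2\le\epsilon^2+\sum_l2^{-l}\delta_l^2\le C\epsilon^2 .$$
The sets $E_l$ are disjoint, so the direct sum of the features $1_{E_l}\chi_l$ has norm at most $1$. It represents $\tilde f$ with
$$\gamma^2\le C\sum_l\delta_l^{2-v}\le C\epsilon^{2-v}\quad(v>2),\qquad\gamma^2\le C\log^3n\quad(v=2).$$
Lemma 2 gives the stated rates.

*Step 3: optimality.* Let $P$ be uniform on $[0,1)$, let $w_j$ be the Walsh functions, and take $\mathcal F=\{j^{-1/v}w_j:j\ge1\}$. This class is of VC type $(2,v)$.

Choose a power of two $M\in[n,2n)$. The vector $(\mathbb G_nw_j)_{j\le M}$ is determined by the counts in $2M$ dyadic intervals, so it takes at most $2^{n+2M}\le8^M$ values. The vector $(\mathbb G_Pw_j)_{j\le M}$ is standard Gaussian, so it lies within $1/16$ of a given point in maximum norm with probability at most $16^{-M}$. Under every coupling, therefore,
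$$\sup_{\mathcal F}|\mathbb G_n-\mathbb G_P|\ge(2n)^{-1/v}/16$$
with probability at least $1-2^{-n}$. ∎

**Proof of Theorem 2(c).** If $k(x)=\int e^{i\langle\omega,x\rangle}\nu(d\omega)$, then
$$k((x-y)/h)=\int e^{i\langle\omega,x\rangle/h}\,e^{-i\langle\omega,y\rangle/h}\,\nu(d\omega).$$
This is a factorization through $L^2(|\nu|)$, viewed as a real Hilbert space, with $\gamma=|\nu|(\mathbb R^d)$. Apply Lemma 2 with $\epsilon=0$. ∎

**Proof of Theorem 3.** Take an optimal factorization $A=UV$. Each summand can be written as $X_i=U(V_i-EV_i)$, where the $V_i$ are independent and $|V_i|\le1$. Inequality (2) gives the upper bound.

For the lower bound, let $B$ be an invertible $k\times k$ submatrix of $A$. Use each of the corresponding $k$ columns of $A$ exactly $2N$ times, with independent signs. The $k$ corresponding coordinates of $S$ lie in the lattice $2B\mathbb Z^k$. Those of $Z$ have law $N(0,2NBB^\top)$, which tends to the uniform law modulo this lattice as $N\to\infty$. Hence, for every coupling,
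$$P(|S-Z|_\infty\le\delta)\le\delta^k/|\det B|+o(1).$$
It follows that $\Delta(A)\ge\frac12|\det B|^{1/k}$. Matoušek, Nikolov and Talwar [MNT] proved that $\gamma_2(A)\le C\log(2M)\max_{k,B}|\det B|^{1/k}$, which completes the proof. ∎

## 4. Partitioning-based M-estimators

Let $(x_i,y_i)$ be i.i.d. with a fixed law, and let $\mathcal Q$ be a compact interval or a point. The loss $\ell(y,\theta,q)$, which includes any link function, is continuous in $\theta$ with one-sided derivatives $\psi_\pm$.

The target $\mu_0(x,q)$ is bounded, and the score is $\varepsilon_i(q)=\psi_+(y_i,\mu_0(x_i,q),q)$. Given a basis $\mathbf p=(p_1,\dots,p_K)^\top$, assume there are coefficients $\beta_0(q)$ with
$$a_n=\sup_{x,q}|\mathbf p(x)^\top\beta_0(q)-\mu_0(x,q)|\to0.$$

The estimator is $\hat\mu(x,q)=\mathbf p(x)^\top\hat\beta(q)$. Its coefficients are obtained from the objective $\sum_i\ell(y_i,\mathbf p(x_i)^\top b,q)$ in one of two ways.

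- **Convex case.** The loss is convex in $\theta$, and $\hat\beta(q)$ is any minimizer over $\mathbb R^K$.
- **Box case.** The loss is arbitrary, and $\hat\beta(q)$ is any *local* minimizer over $\{|b|_\infty\le R\}$, for a fixed $R>\sup_{n,q}|\beta_0(q)|_\infty$.

Let $\Theta$ be a compact interval containing a fixed-width neighbourhood of the range of $\mu_0$. In the box case it must also contain all values $\mathbf p(x)^\top b$ with $|b|_\infty\le R$. Constants below do not depend on $n$.

**(A1) Local basis.** We have $\sum_k|p_k(x)|\le C$, $P(p_k(x_1)\ne0)\le C/K$ and $E[\mathbf p\mathbf p^\top]\succeq(c/K)I$. In the graph joining $k$ and $l$ when $p_kp_l\not\equiv0$, balls of radius $r\ge1$ have at most $Cr^d$ vertices.

**(A2) Identification and continuity.** For $\theta\in\Theta$,
$$E[\psi_\pm(y_1,\theta,q)\mid x_1=x]=(\theta-\mu_0)\,g(x,\theta,q),$$
where $c\le g\le C$ and $|g(x,\theta,q)-g(x,\mu_0,q)|\le C|\theta-\mu_0|$. For some $\alpha\in(0,1]$,
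$$E\big[(\psi_\pm(y_1,\theta,q)-\varepsilon_1(q))^2\mid x_1=x\big]\le C|\theta-\mu_0|^{2\alpha}.$$

**(A3) Envelope and complexity.** There is $\bar\psi(x,y)\ge1$ with $|\psi_\pm|\le\bar\psi$ on $\Theta\times\mathcal Q$. Either $\sup_xE[\bar\psi^\nu\mid x]<\infty$ for some $\nu>2$, or $\bar\psi$ is bounded and we set $\nu=\infty$. The classes
$$\{\varepsilon(q)/\bar\psi\}_q\qquad\text{and}\qquad\{1\{p_k(x)\ne0\}\,\psi_\pm(y,\mathbf p(x)^\top b,q)/\bar\psi\}_{b,q}$$
are of VC type uniformly in $k$ and $n$. Here $b$ ranges over the vectors for which $\mathbf p^\top b$ takes values in $\Theta$.

**(A4) Variation.** The total variation of $q\mapsto\varepsilon_i(q)$ is at most $C\bar\psi(x_i,y_i)$.

Condition (A1) follows from Assumptions 1–3 of [CFS]. Only boundedly many coordinates of $b$ matter on the support of $p_k$. So the second class in (A3) is of VC type for scores built from Hölder functions and monotone indicators.

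The conditions cover the four examples of [CFS], under the regularity assumptions made there and with a link whose derivative does not vanish on $\Theta$. Quantile regression has $(\alpha,\nu)=(\frac12,\infty)$. Distribution and logistic regression have $(\alpha,\nu)=(1,\infty)$. For $L_p$ regression with $1<p\le2$ one may take $\alpha=p-1$.

Define
$$r_n=\sqrt{\frac{K\log n}n},\qquad H_q=K\,E[\mathbf p\mathbf p^\top g(x_1,\mu_0,q)],\qquad S_n(q)=\sqrt{\frac Kn}\sum_i\mathbf p(x_i)\varepsilon_i(q).$$

**Theorem 4.** *Assume (A1)–(A3), $r_n\to0$ and $n^{1/\nu}r_n=O(1)$. For parts (c) and (d), assume also (A4).*

**(a) Uniform rate.** *$\sup_q|\hat\beta(q)-\beta_0(q)|_\infty=O_P(r_n+a_n)$. The same bound holds for $\sup_{x,q}|\hat\mu-\mu_0|$.*

**(b) Bahadur representation.**
$$\sup_q\big|\hat\beta(q)-\beta_0(q)+\sqrt{K/n}\,H_q^{-1}S_n(q)\big|_\infty=O_P\big(r_n^{1+\alpha}+n^{1/\nu}r_n^2+a_n\big).$$

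**(c) Strong approximation.** *There is a centred Gaussian process $Z_n$ with the covariance of $S_n$ such that*
$$\sup_q|S_n(q)-Z_n(q)|_\infty=O_P\big(n^{1/\nu}\sqrt{K/n}\,\log^2n\big).$$
*If $\mathcal Q$ is a point, $\log^2n$ can be replaced by $\log n$.*

**(d) Confidence bands.** *Suppose also that $|\mathbf p(x)|\ge c$, that $E[\varepsilon_1(q)^2\mid x_1]\ge c$, and that*
$$r_n^\alpha\log n+n^{1/\nu}r_n\log^2n+a_n\sqrt{n\log n/K}\to0.\tag{9}$$
*Let $\hat\mu^*$ be the estimator computed after keeping each observation independently with probability $\frac12$. For $\vartheta\in(0,1)$, let $\hat c$ be the $(1-\vartheta)$-quantile of $\sup_{x,q}|\hat\mu^*-\hat\mu|$ given the data. Then*
$$P\Big(\sup_{x,q}|\hat\mu-\mu_0|\le\hat c\Big)\to1-\vartheta.$$

For bounded scores, part (a) needs only $K\log n/n\to0$ and $a_n\to0$. This answers the open question in Section 4.4 of [CFS]. If also $\alpha\ge\frac12$, condition (9) reduces to $K\log^5n/n\to0$ together with undersmoothing.

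The key to part (a) is a one-sided form of the exponential weighting argument familiar from the stability theory of $L^2$ projections [DDW].

**Lemma 3.** *Let $H$ be symmetric, with $H\succeq cI$ and $|H_{kl}|\le C$. Suppose $H_{kl}=0$ unless $k$ and $l$ are equal or adjacent in the graph of (A1). If $\delta\in\mathbb R^K$ satisfies*
$$\delta_k(H\delta)_k\le\epsilon|\delta_k|\qquad\text{for all }k,$$
*then $|\delta|_\infty\le C'\epsilon$. In particular, $|H^{-1}z|_\infty\le C'|z|_\infty$ for all $z$.*

*Proof.* Fix $k_0$ and $\kappa\in(0,1]$. Put $w_k=e^{-\kappa\operatorname{dist}(k,k_0)}$ and $z_k=w_k\delta_k$. By symmetry of $H$,
$$\sum_kw_k^2\delta_k(H\delta)_k=z^\top Hz+\frac12\sum_{k,l}H_{kl}(w_k-w_l)^2\delta_k\delta_l .$$
For adjacent vertices, $(w_k-w_l)^2\le2\kappa^2w_kw_l$. Degrees are bounded, so for a small fixed $\kappa$ the right side is at least $\frac c2|z|^2$.

The left side is at most $\epsilon|w||z|$, and $|w|\le C$ by the polynomial growth of balls. Hence $|\delta_{k_0}|\le|z|\le C'\epsilon$. ∎

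**Proof of Theorem 4.** Put $M_n=n^{1/\nu}$, or $M_n=\sup\bar\psi$ if $\nu=\infty$. With probability tending to one, $\max_i\bar\psi(x_i,y_i)\le M_n$. Moreover,
$$E\big[\bar\psi^j1\{\bar\psi>M_n\}\mid x\big]\le CM_n^j/n,\qquad j=1,2.\tag{10}$$
We may therefore apply (7) after truncating at $M_n$ and rescaling. The bounds in parts (a) and (b) hold with probability tending to one, uniformly in $q$.

**(a)** For $s=\pm1$ define
$$G_k^s(b,q)=\frac Kn\sum_ip_k(x_i)\,\psi_{\operatorname{sgn}(sp_k(x_i))}\big(y_i,\mathbf p(x_i)^\top b,q\big).$$
Then $sG_k^s$ is $K/n$ times the directional derivative of the objective along $se_k$.

By (A2), the mean $\bar G$ of $G^s$ does not depend on $s$, and in maximum norm
$$\bar G(b,q)=H(b,q)(b-\beta_0(q))+O(a_n),\qquad H(b,q)=K\,E[\mathbf p\mathbf p^\top g(x_1,\mathbf p^\top b,q)].\tag{11}$$
Every $H(b,q)$ satisfies the hypotheses of Lemma 3, and so does $H_q$.

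The functions $p_k\psi_\pm$ have second moment $O(1/K)$. Hence (7), (10) and a union bound over $k$ give
$$\max_{k,s}\sup_{b,q}|G^s_k-\bar G_k|\le C(r_n+M_nr_n^2)\le Cr_n .$$

Now let $b$ be a local minimizer over a box that contains $\beta_0(q)$ and on which $\mathbf p^\top b\in\Theta$. Put $\delta=b-\beta_0(q)$. If $\delta_k\ne0$, the direction $se_k$ with $s=-\operatorname{sgn}\delta_k$ is feasible, so $\delta_kG_k^s(b,q)\le0$. Thus
$$\delta_k\,(H(b,q)\delta)_k\le C(r_n+a_n)|\delta_k|\qquad\text{for all }k.$$
Lemma 3 gives $|\delta|_\infty\le C(r_n+a_n)$. This proves the box case.

In the convex case, apply the same argument to a small box of fixed radius centred at $\beta_0(q)$. All minimizers over that box are interior, so they are global minimizers. The set of global minimizers is convex and does not meet the boundary of the box, so it lies inside the box.

**(b)** By (a), $\hat\beta(q)$ is an interior point. Hence $G_k^{+}\ge0\ge G_k^{-}$ at $\hat\beta(q)$.

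Put $\bar r=r_n+a_n$. When $|b-\beta_0(q)|_\infty\le C\bar r$, the functions $p_k(\psi_\pm-\varepsilon(q))$ have second moment $O(\bar r^{2\alpha}/K)$. By (7) and (10), uniformly over such $b$,
$$\big|G_k^s(b,q)-\sqrt{K/n}\,S_{n,k}(q)-\bar G_k(b,q)\big|\le C(r_n\bar r^\alpha+M_nr_n^2).$$
Using both signs $s$, the same quantity bounds $|\sqrt{K/n}\,S_n(q)+\bar G(\hat\beta(q),q)|_\infty$.

By (11) and (A2), $\bar G(\hat\beta(q),q)=H_q(\hat\beta(q)-\beta_0(q))+O(\bar r^2+a_n)$. Multiply by $H_q^{-1}$ and apply Lemma 3. The claim follows because $r_n\bar r^\alpha+\bar r^2\le C(r_n^{1+\alpha}+a_n)$.

**(c)** Let $\tilde\varepsilon=\varepsilon\,1\{\bar\psi\le M_n\}$. The class $\mathcal F=\{p_k\tilde\varepsilon(q)/(CM_n):k\le K,\ q\in\mathcal Q\}$ is of VC type with $A\le Cn$. Its net $\mathcal F_0$ involves polynomially many points $q_1<\dots<q_m$.

Set $\tilde\varepsilon(q_0)=0$, and use (8) to write $1\{l\le j\}=\langle u_j,\chi(l)\rangle$. Then
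$$p_k\,\tilde\varepsilon(q_j)=\Big\langle e_k\otimes u_j,\ \mathbf p\otimes\sum_{l\le m}\big(\tilde\varepsilon(q_l)-\tilde\varepsilon(q_{l-1})\big)\chi(l)\Big\rangle .$$
By (A4), the second vector has norm at most $CM_n$. So Lemma 2 applies with $\epsilon=0$ and $\gamma=O(\log n)$, or $\gamma=O(1)$ if $\mathcal Q$ is a point. Multiplying by $CM_n\sqrt K$ gives the claimed bound for the truncated scores.

Extend the bridge to the remainders $p_k(\varepsilon-\tilde\varepsilon)$. Their sample values all vanish with probability tending to one. By (10), their means contribute $O(M_n\sqrt{K/n})$. By (10), (A3), and the inequalities of Dudley and Borell, their Gaussian counterpart contributes $O_P(M_n\sqrt{K\log n/n})$. This proves (c). The only property of the basis used in this part is $|\mathbf p|\le C$.

**(d)** Put $\Upsilon(z)=\sup_{x,q}|\mathbf p(x)^\top H_q^{-1}z(q)|$. By Lemma 3, $\Upsilon(z)\le C\sup_q|z(q)|_\infty$. Let $F_n$ be the distribution function of $\Upsilon(Z_n)$.

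The Gaussian variables $\mathbf p(x)^\top H_q^{-1}Z_n(q)$ have variances bounded above and away from zero. By Dudley's and Borell's inequalities, $E\Upsilon(Z_n)\le C\sqrt{\log n}$. The anti-concentration inequality [CCK, Lemma A.1] therefore gives
$$\sup_tP(|\Upsilon(Z_n)-t|\le\epsilon)\le C\epsilon\big(\sqrt{\log n}+\sqrt{\log(e/\epsilon)}\big),\qquad0<\epsilon\le1.$$
So $F_n$ is continuous, and perturbations of size $o_P(\log^{-1/2}n)$ change it by $o(1)$ uniformly.

Let $V=\sqrt{n/K}\sup|\hat\mu-\mu_0|$. By (b), (c) and (9), $V=\Upsilon(Z_n)+o_P(\log^{-1/2}n)$. Hence $P(V\le t)=F_n(t)+o(1)$ uniformly in $t$.

The half-sample estimator uses the loss $\omega_i\ell$, with $\omega_i$ uniform on $\{0,2\}$. This loss satisfies the same assumptions, with the same $H_q$. Subtracting the two Bahadur representations gives
$$V^*:=\sqrt{n/K}\,\sup|\hat\mu^*-\hat\mu|=\Upsilon(S_n^*)+o_P(\log^{-1/2}n),$$
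where $S_n^*(q)=\sqrt{K/n}\sum_i(\omega_i-1)\mathbf p(x_i)\varepsilon_i(q)$.

We use the two-replicate device of [BK]. Take a second independent set of weights $\omega_i'$, giving $V^{**}$ and $S_n^{**}$. Apply the proof of (c) to the stacked vector $((\omega_i-1)\mathbf p,(\omega'_i-1)\mathbf p)$. The processes $S_n^*$ and $S_n^{**}$ are uncorrelated, and each has the covariance of $S_n$. Their Gaussian approximations are therefore *independent* copies of $Z_n$.

Let $\hat F$ be the distribution function of $V^*$ given the data. Uniformly in $t$,
$$E\hat F(t)=F_n(t)+o(1),\qquad E\hat F(t)^2=P(V^*\le t,\,V^{**}\le t)=F_n(t)^2+o(1).$$
Hence $\sup_tE(\hat F(t)-F_n(t))^2\to0$.

For each small $\delta>0$, it follows that $\sqrt{n/K}\,\hat c$ lies between the $(1-\vartheta-\delta)$- and $(1-\vartheta+\delta)$-quantiles of $F_n$ with probability tending to one. The coverage probability is then within $\delta+o(1)$ of $1-\vartheta$. Let $\delta\to0$. ∎
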